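\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\allowdisplaybreaks
\title[The anisotropic Firey problem]{The anisotropic Firey problem and the logarithmic Brunn--Minkowski inequality without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
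\thanks{\noindent\textbf{MSC (2020)} 53E10, 52A40, 35K55, 35J96}

\begin{abstract}
We study convex hypersurfaces moving with speed $fK^\alpha$ in a space form $\mathbb{N}^{n+1}(\kappa)$, where $K$ is the Gauss curvature and $f$ is any smooth positive function of position and normal which is even in the normal. For $n\le4$ and all $\alpha\ge1$ we show that every closed strictly convex hypersurface converges after rescaling to the Wulff shape that $f$ determines at the extinction point. This range of $\alpha$ is optimal, and it contains Firey's worn stone problem in every smooth three-dimensional normed space. For $n\ge5$ the same holds when $\alpha\ge\alpha_n$, with an explicit $\alpha_n\sim\frac18\log n$. As a step in the proof, the logarithmic Brunn--Minkowski inequality is extended, in all dimensions, from symmetric convex bodies to convex bodies with centroid at the origin.
\end{abstract}

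\maketitle

\section{Introduction}

Firey \cite{F} proposed the Gauss curvature flow as a model for the abrasion of stones. If the rate of wear is allowed to depend on the direction, one is led to the flow of closed convex hypersurfaces in $\R^{n+1}$
\begin{equation}\label{euclid flow}
X_\tau=-f(\nu)K^\alpha\nu,\qquad\alpha>0.
\end{equation}
Here $\nu$ is the outer unit normal, $K$ is the Gauss curvature, and $f$ is a smooth positive function on $\Sn$. Solutions shrink to a point in finite time \cite{Tso,Chow,A00}, and the basic problem is to identify their final shape.

For $f\equiv1$ and $\alpha=1$, Firey showed that centrally symmetric surfaces become round, and conjectured that the symmetry is not needed. Andrews \cite{A99} proved the conjecture for $n=2$. In all dimensions, Guan--Ni \cite{GN} ($\alpha=1$) and Andrews--Guan--Ni \cite{AGN} ($\alpha>\frac1{n+2}$) obtained convergence to a soliton, and Brendle--Choi--Daskalopoulos \cite{BCD} showed that this soliton is a sphere. Chen--Huang \cite{CH} carried these results over to the sphere and to hyperbolic space.

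Let $W=-W$ be a smooth convex body with support function $u_W$ and Gauss curvature $K_W>0$. With $f=u_WK_W^{-\alpha}$, equation (\ref{euclid flow}) is the flow by the $\alpha$-th power of the Gauss curvature of the normed space with unit ball $W$, and the \emph{Wulff shape} $W$ shrinks homothetically. The anisotropic form of Firey's problem asks whether every convex body approaches the shape $W$. For curves this was settled by Gage \cite{Gage} and Gage--Li \cite{GL}; see \cite{A98} for other powers. For $n\ge2$, convergence to some soliton is known when $\frac1{n+2}<\alpha\le\frac1n$ \cite{A00}, and weak convergence along a sequence of times is known when $\alpha>\frac1{n+2}$ \cite{BG}.

The obstacle is the classification of solitons. They solve the $L_p$-Minkowski problem
\begin{equation}\label{soliton}
u^{1-p}\det(\nabla^2u+uI)=c\,f^{1/\alpha},\qquad p=1-\frac1\alpha .
\end{equation}
For $\alpha\ge1$, uniqueness among \emph{symmetric} bodies is governed by the logarithmic Brunn--Minkowski conjecture of B\"or\"oczky--Lutwak--Yang--Zhang \cite{BLYZ}. Partial results were obtained in \cite{KM,CHLL}, and a proof of that conjecture was recently released by OpenAI \cite{OAI}. As in Firey's original work, this leaves out bodies without symmetry. Uniqueness among \emph{all} convex bodies is known when $f$ is close to a constant, by Chen--Feng--Liu \cite{CFL} and B\"or\"oczky--Saroglou \cite{BS}. We are not aware of such a result for general even $f$ in any dimension $n\ge2$.

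In this paper we treat arbitrary even anisotropies and arbitrary convex initial data. We work in the simply connected space form $\mathbb{N}^{n+1}(\kappa)$, $\kappa\in\{0,\pm1\}$, and let $f$ depend on the position as well:
\begin{equation}\label{main flow}
\left\{\begin{aligned}
X_\tau&=-f(X,\nu)K^\alpha\nu,\\
X(0)&=X_0.
\end{aligned}\right.
\end{equation}
Define
\begin{equation}\label{alpha n}
\alpha_n=1\quad(n\le4),\qquad
\alpha_n=\frac{(1+k_n)^2}{4k_n}\quad(n\ge5),\qquad k_n=\frac{n+2}{2n}\log(n+1).
\end{equation}
For instance, $\alpha_5<1.013$, $\alpha_{99}<1.2$, and $\alpha_n<2$ for $n\le10^5$. Our main result is the following.

\begin{theorem}\label{main}
Let $f$ be a smooth positive function on the unit tangent bundle of $\mathbb{N}^{n+1}(\kappa)$ with $f(q,-\nu)=f(q,\nu)$, and let $\alpha\ge\alpha_n$. Let $X_0$ be the smooth, strictly convex boundary of a convex body. Then the solution of (\ref{main flow}) shrinks to a point $q_0$ in finite time, and after rescaling to unit volume it converges in the $C^\infty$-topology to $\partial W$. Here $W\subset T_{q_0}\mathbb{N}^{n+1}(\kappa)$ is the only convex body of unit volume which solves (\ref{soliton}) with $f=f(q_0,\cdot)$, and $W=-W$.
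\end{theorem}

In particular, the anisotropic Firey problem has a positive answer for the Gauss curvature flow of surfaces in $\R^3$. For $n\le4$ the range of $\alpha$ cannot be enlarged: if $\frac1{n+2}<\alpha<1$, there are even $f$ with several solitons \cite[Theorem 1.7]{Mil}. Evenness of $f$ cannot be dropped either \cite{Yag,CLZ}. For $n\ge5$ we expect the theorem to hold for all $\alpha\ge1$, but our proof does not cover $1\le\alpha<\alpha_n$.

Theorem \ref{main} rests on a symmetry theorem which requires no regularity. Write $u_\Omega$ and $S_\Omega$ for the support function and the surface area measure of a convex body $\Omega$, and call $\Omega$ \emph{centered} if its centroid is the origin.

\begin{theorem}\label{symmetry}
Let $\alpha\ge1$, and let $\Omega\subset\R^{n+1}$ be a convex body containing the origin for which the measure $u_\Omega^{1/\alpha}dS_\Omega$ is even. If $\alpha\ge\alpha_n$, or if $\Omega$ is centered, then $\Omega=-\Omega$.
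\end{theorem}

Thus, in dimensions up to five, a convex body with even cone-volume measure is symmetric. To prove Theorem \ref{symmetry} we compare $\Omega$ with $-\Omega$, and so we need the logarithmic Brunn--Minkowski inequality outside the symmetric class. For a positive continuous function $h$ on the unit sphere, put $[h]=\{x:\langle x,\theta\rangle\le h(\theta)\text{ for all }\theta\}$.

\begin{theorem}\label{logBM}
Let $\Omega_0,\Omega_1$ be centered convex bodies in $\R^N$, $N\ge2$. Then
\[
\big|[u_{\Omega_0}^{1-s}u_{\Omega_1}^s]\big|\ge|\Omega_0|^{1-s}|\Omega_1|^s,\qquad0\le s\le1 .
\]
\end{theorem}

This inequality was conjectured by B\"or\"oczky--Kalantzopoulos \cite{BK}, who proved it for bodies with $N$ independent reflection symmetries; see also the survey \cite{Bor}. In the plane, Xi--Leng \cite{XL} proved a non-symmetric version for a different choice of origin.

Our approach is as follows. The method of \cite{OAI}, which is based on moment maps, gives an infinitesimal inequality at every centered measure. The bodies $[u_{\Omega_0}^{1-s}u_{\Omega_1}^s]$ are not centered, so this inequality cannot be integrated directly. We therefore replace the volume by
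\begin{equation}\label{tilted}
\cV(\Omega)=\min_{\ell\in\R^N}\int_\Omega e^{\langle\ell,x\rangle}dx,
\end{equation}
which turns out to satisfy the inequality for every choice of origin. The second ingredient is that a centered body and its reflection have the same covariance. By applying Theorem \ref{logBM} in one more dimension, we convert this into a strictly stronger inequality between $\Omega$ and $-\Omega$ (Proposition \ref{refined}). The gain absorbs the error caused by the fact that a soliton need not be centered.

Section 2 collects known facts. Theorem \ref{logBM} is proved in Section 3. Section 4 contains the proof of Theorem \ref{symmetry} and the uniqueness of solitons. In Section 5 we study the entropy of the rescaled flow, and in Section 6 we complete the proof of Theorem \ref{main}.

\section{Preliminaries}

Throughout, $N=n+1$ and repeated indices are summed. A convex body is a compact convex set with nonempty interior. We use the following facts from \cite{Sch}. The measure $S_\Omega$ is weakly continuous in $\Omega$, determines $\Omega$ up to translation, and equals $K^{-1}d\theta$ in the smooth strictly convex case. It satisfies
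\begin{equation}\label{Minkowski}
\int\theta\,dS_\Omega=0,\qquad\int u_\Omega\,dS_\Omega=N|\Omega|,\qquad
\int u_{\Omega'}\,dS_\Omega\ge N|\Omega|^{1-\frac1N}|\Omega'|^{\frac1N}.
\end{equation}
If $0\in\Int\Omega$ and $g$ is continuous, Aleksandrov's lemma gives
\begin{equation}\label{Aleksandrov}
\frac d{ds}\Big|_{s=0}\big|[u_\Omega e^{sg}]\big|=\int g\,u_\Omega\,dS_\Omega .
\end{equation}
If $\Omega$ is centered and $\Sigma=|\Omega|^{-1}\int_\Omega x\otimes x\,dx$, then
\begin{equation}\label{centered bounds}
u_\Omega(-\theta)\le Nu_\Omega(\theta),\qquad
\langle\Sigma^{-1}x,x\rangle\le N(N+2)\quad(x\in\Omega).
\end{equation}
The first bound is classical, and the second is \cite[Theorem 4.1]{KLS}.

\begin{lemma}\label{moment map}
Let $\mu=e^{-V}dx$ be a probability measure on $\R^N$ with barycenter $0$, where $V$ is smooth and $D^2V\ge\varepsilon I$ for some $\varepsilon>0$. Then there is a smooth function $\psi$ on $\R^N$ with $D^2\psi\ge\varepsilon I$ and
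\begin{equation}\label{KE}
\log\det D^2\psi=\langle x,D\psi\rangle-\psi-V.
\end{equation}
\end{lemma}

Here $\psi$ is the Legendre transform of the convex function $\varphi$, constructed by Cordero-Erausquin and Klartag \cite{CK}, whose gradient pushes $e^{-\varphi}dx$ forward to $\mu$. Smoothness follows from the regularity of optimal transport \cite{CF}, and the Hessian bound is \cite[Corollary 2.4]{Fa}.

Finally we recall the reduction of (\ref{main flow}) to Euclidean space. For $\kappa=\pm1$, project centrally onto the tangent space at a point $q$; when $\kappa=1$, the hypersurface is required to lie in the open hemisphere around $q$. By \cite[Lemmas 2.1 and 2.2]{CH}, the image moves by
\begin{equation}\label{projected}
X_\tau=-\Psi(X,\nu)K^\alpha\nu,\qquad
\Psi=f\cdot(1+\kappa|X|^2)^{\frac{1+(n+2)\alpha}2}(1+\kappa\langle X,\nu\rangle^2)^{\frac{1-(n+2)\alpha}2},
\end{equation}
where $X,\nu,K$ are now Euclidean and $f$ is evaluated at the corresponding point and normal of the space form. In particular, $\Psi$ is smooth and positive, and $\Psi(0,\cdot)=f(q,\cdot)$. For $\kappa=0$ we simply move $q$ to the origin.

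\begin{lemma}[{\cite[Theorem 3.1 and its proof]{CH}}]\label{point}
Let $\alpha>0$ and let $\Psi$ be smooth and positive. A smooth closed strictly convex hypersurface moving by $X_\tau=-\Psi(X,\nu)K^\alpha\nu$ stays smooth and strictly convex until it shrinks to a point at a finite time $T^*$. Its outer and inner radii satisfy $r_+^2\le Cr_-$ on $[0,T^*)$.
\end{lemma}

\section{The logarithmic Brunn--Minkowski inequality}

The goal of this section is the following statement about the functional (\ref{tilted}).

\begin{theorem}\label{tilted BM}
Let $\Omega_0,\Omega_1\subset\R^N$ be convex bodies with the origin in their interiors, and let $\Omega_s=[u_{\Omega_0}^{1-s}u_{\Omega_1}^s]$. Then $\cV(\Omega_s)\ge\cV(\Omega_0)^{1-s}\cV(\Omega_1)^s$ for $0\le s\le1$.
\end{theorem}

Always $\cV(\Omega)\le|\Omega|$. The integral in (\ref{tilted}) is convex in $\ell$, so equality holds when $\Omega$ is centered. Hence Theorem \ref{tilted BM} implies Theorem \ref{logBM}.

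\begin{corollary}\label{logM}
If $\Omega_0,\Omega_1\subset\R^N$ are centered, then
\[
\int u_{\Omega_0}\log\frac{u_{\Omega_1}}{u_{\Omega_0}}\,dS_{\Omega_0}\ge|\Omega_0|\log\frac{|\Omega_1|}{|\Omega_0|}.
\]
\end{corollary}

\begin{proof}
Since $u_{\Omega_s}\le u_{\Omega_0}^{1-s}u_{\Omega_1}^s$, Theorem \ref{logBM} and (\ref{Minkowski}) give
\[
\int u_{\Omega_0}^{1-s}u_{\Omega_1}^s\,dS_{\Omega_0}\ge N|\Omega_0|\big(|\Omega_1|/|\Omega_0|\big)^{s/N}.
\]
The two sides agree at $s=0$, and we compare their derivatives there.
\end{proof}

\begin{remark}
Lemmas \ref{tensor}--\ref{variance} follow the method used for even measures in \cite{OAI}, although the details may differ, and we claim no credit for that method. We give full proofs because we need them without evenness. The minimizer $\ell$ in (\ref{tilted}) is familiar in toric geometry as the vector field of a K\"ahler--Ricci soliton \cite{WZ}.
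\end{remark}

\subsection{A variance estimate}
Let $\mu$, $V$, $\psi$ be as in Lemma \ref{moment map}. In this subsection, integrals and $L^2$ norms are taken with respect to $\mu$. Put
\[
H=D^2V,\qquad G=(D^2\psi)^{-1},\qquad Z_i=G_{ij}\partial_j,\qquad C_{ijk}=Z_kG_{ij}.
\]
The matrix $G$ is positive definite and bounded. The $Z_i$ are the coordinate vector fields of the chart $D\psi$, so they commute. As $G_{ij}=Z_ix_j$, the tensor $C_{ijk}$ is totally symmetric. Differentiating (\ref{KE}) gives
\begin{equation}\label{stein}
\partial_jG_{ij}=\psi_{jk}C_{ijk}=G_{ij}V_j-x_i .
\end{equation}
Let $\delta Y=V_iY_i-\partial_iY_i$ be the adjoint of $D$; on matrices, $\delta$ acts row by row. By (\ref{stein}), the adjoint of $Z_k$ is $Z_k^*=x_k-Z_k$, and
\[
\cL w:=-\delta(GDw)=G_{ij}w_{ij}-x_iw_i=\psi_{jk}Z_jZ_kw-V_jZ_jw .
\]
Apply $Z_a$ to the second equality in (\ref{stein}), and use $Z_aC_{ijk}=Z_jZ_kG_{ia}$. This yields the identity (see also \cite{Kl})
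\begin{equation}\label{LG}
\cL G_{ia}=(GHG)_{ia}-G_{ia}+\psi_{jl}\psi_{km}C_{ijk}C_{alm}.
\end{equation}

For $v\in C_c^\infty(\R^N)$ define
\[
U=D^2v,\qquad B=GU,\qquad Q=GUG,\qquad Y=\delta Q .
\]
Then
\begin{equation}\label{Y}
Y_i=Z_k^*B_{ik}=x_kB_{ik}-C_{ijk}v_{jk}-G_{im}G_{jk}v_{jkm}=-Z_i(\cL v+v),
\end{equation}
and hence $\delta Y=\cL(\cL+1)v$.

\begin{lemma}\label{tensor}
For every $v\in C_c^\infty(\R^N)$,
\[
\int(\delta Y)^2\ge\int\langle HY,Y\rangle+\int\tr(HQG^{-1}Q).
\]
\end{lemma}

\begin{proof}
Let $P_{ij}=\partial_jY_i$. Two integrations by parts give
\[
\int(\delta Y)^2=\int\langle HY,Y\rangle+\int\tr P^2 .
\]
By (\ref{Y}), $PG$ is symmetric, and so is $BG=Q$. Thus $P-B$ has real eigenvalues, and
\begin{equation}\label{PB}
\tr P^2\ge2\tr(PB)-\tr B^2 .
\end{equation}
Differentiating $Y_i=Z_k^*B_{ik}$, we find
\[
P_{ij}=B_{ij}+Z_k^*(\partial_jB_{ik})-\partial_jG_{km}\,\partial_mB_{ik}.
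\]
Therefore $\int\tr(PB)=\int(\tr B^2+J_1)$, where
\[
J_1=\partial_jB_{ik}\,Z_kB_{ji}-\partial_jG_{km}\,\partial_mB_{ik}\,B_{ji}.
\]
Next, $\tr(HQG^{-1}Q)=\tr(GHG\cdot UGU)$. We substitute for $GHG$ from (\ref{LG}) and integrate by parts. The result is $\int\tr(HQG^{-1}Q)=\int(\tr B^2-J_2)$, where
\[
J_2=C_{ijk}\,\partial_k(UGU)_{ij}+\psi_{jl}\psi_{km}C_{ijk}C_{alm}(UGU)_{ia}.
\]
In view of (\ref{PB}), it remains to show that $2J_1+J_2\ge0$.

Both $J_1$ and $J_2$ are invariant under linear changes of coordinates. At a given point we may thus assume $G=I$ and $U=\mathrm{diag}(\lambda_1,\dots,\lambda_N)$. At this point, with no summation,
\[
\partial_jB_{ik}=v_{ijk}+\lambda_kC_{ijk},\qquad
\partial_k(UGU)_{ij}=(\lambda_i+\lambda_j)v_{ijk}+\lambda_i\lambda_jC_{ijk}.
\]
Put $m_{ij}=\frac12(\lambda_i+\lambda_j)$. By the symmetry of $v_{ijk}$ and $C_{ijk}$,
\begin{align*}
J_1&=\sum_{i,j,k}(v_{ijk}+\lambda_kC_{ijk})v_{ijk}=\sum_{i,j,k}\big(v_{ijk}^2+m_{ij}C_{ijk}v_{ijk}\big),\\
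J_2&=\sum_{i,j,k}\big(2m_{ij}C_{ijk}v_{ijk}+(\lambda_i\lambda_j+\lambda_i^2)C_{ijk}^2\big)
=2\sum_{i,j,k}\big(m_{ij}C_{ijk}v_{ijk}+m_{ij}^2C_{ijk}^2\big).
\end{align*}
Hence $2J_1+J_2=2\sum_{i,j,k}(v_{ijk}+m_{ij}C_{ijk})^2\ge0$.
\end{proof}

\begin{lemma}\label{density}
If $w\in L^2(\mu)$ is orthogonal to $\cL(\cL+1)v$ for all $v\in C_c^\infty(\R^N)$, then $w$ is affine.
\end{lemma}

\begin{proof}
By elliptic regularity $w$ is smooth, and $g=\cL w+w$ satisfies $\cL g=0$. For $R\ge1$ take a cutoff function $0\le\chi\le1$, equal to $1$ on the ball of radius $R$, with $|D\chi|+|D^2\chi|\le C/R$. We measure covariant tensors with $G$. Since $G$ is bounded, also $|D\chi|_G+|D^2\chi|_G\le C/R$. The constants below do not depend on $R$.

Let $I=\int\chi^4g^2$. Testing $\cL g=0$ with $\chi^6g$, and $\cL w=g-w$ with $\chi^2w$, we get
\[
\int\chi^6|Dg|_G^2\le CI,\qquad\int\chi^2|Dw|_G^2\le C(1+I^{1/2}).
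\]
It follows that
\begin{align*}
I&=\int\chi^4gw+\int\chi^4(g\cL w-w\cL g)\\
&=\int\chi^4gw+\int\langle GD(\chi^4),wDg-gDw\rangle\le C(I^{1/2}+I^{3/4}).
\end{align*}
So $I\le C$, and therefore $\int|Dw|_G^2<\infty$. Now use the hypothesis with $v=\chi^4w$. It reads $\int\tr\big(D^2w\,G\,D^2(\chi^4w)\,G\big)=0$, whence
\[
\int\chi^4|D^2w|_G^2\le\frac C{R^2}\int\big(|Dw|_G^2+w^2\big).
\]
Letting $R\to\infty$ gives $D^2w=0$.
\end{proof}

\begin{lemma}\label{variance}
Let $r>1$. Suppose that $V=V_0+\sum_i\phi_i(\langle\theta_i,x\rangle)$, a finite sum in which $V_0$ is convex. Suppose that the $\phi_i$ are smooth, positive and convex, grow polynomially together with their first two derivatives, and satisfy
\begin{equation}\label{phi}
(\phi_i')^2\le\frac r{r-1}\phi_i\phi_i'',\qquad y\phi_i'(y)\le r\phi_i(y).
\end{equation}
Let $F=\sum_ic_i\phi_i(\langle\theta_i,x\rangle)$ with $c_i\in\R$, and let $F^\perp$ be the component of $F$ orthogonal in $L^2(\mu)$ to the affine functions. Then
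\[
\int(F^\perp)^2\le A:=\sum_ic_i^2\int\phi_i .
\]
\end{lemma}

\begin{proof}
Take $v\in C_c^\infty(\R^N)$ and put $\Lambda=\int F\,\delta Y$. Integrating by parts once and then twice,
\[
\Lambda=\sum_ic_i\int\phi_i'\langle\theta_i,Y\rangle=\sum_ic_i\int\phi_i''\langle Q\theta_i,\theta_i\rangle .
\]
Note that $H\ge\sum_i\phi_i''\,\theta_i\otimes\theta_i$. The first expression, (\ref{phi}) and the Cauchy--Schwarz inequality give
\[
\frac{r-1}r\Lambda^2\le A\int\langle HY,Y\rangle .
\]
For the second expression we use $\langle Q\theta,\theta\rangle^2\le\langle G\theta,\theta\rangle\langle QG^{-1}Q\theta,\theta\rangle$. Since $Z_k^*1=x_k$ and $G$ is bounded,
\[
\int\phi_i''\langle G\theta_i,\theta_i\rangle=\int\langle\theta_i,x\rangle\phi_i'\le r\int\phi_i\qquad\text{for each }i.
\]
Hence
\[
\frac1r\Lambda^2\le A\int\tr(HQG^{-1}Q).
\]
Adding the two estimates and applying Lemma \ref{tensor}, we obtain $\Lambda^2\le A\int(\delta Y)^2$. By Lemma \ref{density}, $F^\perp$ is a limit in $L^2(\mu)$ of functions of the form $\delta Y$, and the claim follows.
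\end{proof}

\subsection{Concavity}
\begin{proof}[Proof of Theorem \ref{tilted BM}]
Choose finitely many unit vectors $\theta_i$ which lie in no closed hemisphere. Put
\[
h_i(s)=u_{\Omega_0}(\theta_i)^{1-s}u_{\Omega_1}(\theta_i)^s,\qquad
\Pi_s=\{x:\langle\theta_i,x\rangle\le h_i(s)\text{ for all }i\}.
\]
For $r\ge2$ let $\varrho(y)=\frac12(y+\sqrt{y^2+r^{-2}})$. This function is positive and convex, with $y\varrho'\le\varrho$. So the functions $\phi_i=(\varrho/h_i(s))^r$ satisfy (\ref{phi}). Define
\[
V^s(x)=\frac{|x|^2}r+\sum_i\phi_i(\langle\theta_i,x\rangle),\qquad
\Phi(s,\ell)=\log\int_{\R^N}e^{\langle\ell,x\rangle-V^s(x)}dx .
\]
The function $\Phi(s,\cdot)$ is coercive and has positive definite Hessian. It therefore has a unique minimizer $\ell(s)$, which is smooth in $s$. Minimality says precisely that the probability measure $\mu$ proportional to $e^{\langle\ell(s),x\rangle-V^s}dx$ has barycenter $0$. Thus Lemma \ref{variance} applies to $\mu$.

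The numbers $c_i=-r\frac d{ds}\log h_i(s)$ do not depend on $s$. So $\partial_sV^s=\sum_ic_i\phi_i=F$ and $\partial_s^2V^s=\sum_ic_i^2\phi_i$. At $(s,\ell(s))$ we have
\[
\Phi_{ss}=\mathrm{Var}_\mu(F)-A,\qquad\Phi_{s\ell}=-\mathrm{Cov}_\mu(F,x),\qquad\Phi_{\ell\ell}=\mathrm{Cov}_\mu(x,x).
\]
Consequently
\[
\frac{d^2}{ds^2}\Phi(s,\ell(s))=\Phi_{ss}-\Phi_{s\ell}\Phi_{\ell\ell}^{-1}\Phi_{\ell s}=\int(F^\perp)^2d\mu-A\le0,
\]
and $\min_\ell\Phi(s,\ell)$ is concave in $s$.

As $r\to\infty$, $e^{-V^s}$ tends almost everywhere to the indicator function of $\Pi_s$, and $V^s\ge c|x|^2-1$ with $c>0$ independent of $r$. Hence $\Phi(s,\ell)\to\log\int_{\Pi_s}e^{\langle\ell,x\rangle}dx$ for each $\ell$. The limit is coercive because $0\in\Int\Pi_s$. When convex functions converge pointwise to a coercive one, their minima converge. So $\log\cV(\Pi_s)$ is concave in $s$.

Finally, let $\{\theta_i\}$ increase to a dense subset of the sphere. Then $\Pi_s$ decreases to $\Omega_s$, and $\cV(\Pi_s)\to\cV(\Omega_s)$ for the same reason.
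\end{proof}

\section{Uniqueness of solitons}

\subsection{A body and its reflection}
Corollary \ref{logM} for the pair $\Omega,-\Omega$ is the case $\gamma=0$ of the next result.

\begin{proposition}\label{refined}
Let $\Omega\subset\R^N$ be a centered convex body, and write $a(\theta)=u_\Omega(\theta)$ and $b(\theta)=u_\Omega(-\theta)$. If $0\le\gamma\le(N^2(N+2)-1)^{-1}$, then
\begin{equation}\label{refined ineq}
\int a\Big(\log\frac ab+\gamma\Big(\frac ab-1\Big)\Big)dS_\Omega\le0 .
\end{equation}
\end{proposition}

\begin{proof}
Put $\beta=\gamma/(1+\gamma)$, so that $\beta\le1/(N^2(N+2))$. Let $\ell_1,\dots,\ell_{2N}$ be the vectors $\pm\sqrt{N\beta}\,\Sigma^{-1/2}e_i$. By (\ref{centered bounds}), $|\langle\ell_j,x\rangle|\le1$ on $\Omega$ and on $-\Omega$. For $\ell=\ell_j$, consider the two convex bodies
\[
\Omega^\pm_\ell=\{(x,y)\in\R^N\times\R:\ x\in\pm\Omega,\ |y|\le1+\langle\ell,x\rangle\}.
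\]
The bodies $\Omega$ and $-\Omega$ have the same moments of order at most two. So both $\Omega_\ell^+$ and $\Omega_\ell^-$ have volume $2|\Omega|$ and centroid $(\Sigma\ell,0)$.

We move this centroid to the origin and apply Corollary \ref{logM} in $\R^{N+1}$, writing the integral over $\partial\Omega_\ell^+$. The two facets $|y|=1+\langle\ell,x\rangle$ contribute nothing, since their hyperplanes also support $\Omega_\ell^-$. The remaining part of the boundary gives
\[
\int_{\partial\Omega}(1+\langle\ell,x\rangle)\,\Theta\big(a(\nu)-\langle\Sigma\ell,\nu\rangle,\ b(\nu)-\langle\Sigma\ell,\nu\rangle\big)\,d\mathcal H^{n}(x)\ge0 .
\]
Here $\nu$ is the outer normal at $x$, and $\Theta(y_1,y_2)=y_1\log(y_2/y_1)$, which is concave on $(0,\infty)^2$.

For fixed $x\in\partial\Omega$, the numbers $\pi_j=(1+\langle\ell_j,x\rangle)/2N$ are nonnegative with sum $1$. Moreover $\sum_j\pi_j\Sigma\ell_j=\beta x$ and $\langle x,\nu\rangle=a(\nu)$. Summing over $j$ and using Jensen's inequality, we find that $b>\beta a$ almost everywhere and
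\[
\int\Theta\big((1-\beta)a,\ b-\beta a\big)\,dS_\Omega\ge0 .
\]
This implies (\ref{refined ineq}), because
\[
\log\frac{b-\beta a}{(1-\beta)a}=\log\frac ba+\log\Big(1-\gamma\Big(\frac ab-1\Big)\Big)\le\log\frac ba-\gamma\Big(\frac ab-1\Big).\qedhere
\]
\end{proof}

\subsection{Symmetry}
\begin{proof}[Proof of Theorem \ref{symmetry}]
Let $z_0$ be the centroid of $\Omega$, and let $w(\theta)=\frac12(u_\Omega(\theta)+u_\Omega(-\theta))>0$. Let $S^e$ be the even part of $S_\Omega$, and put $dm=w\,dS^e$. Define odd functions $\rho,\sigma,E$ with values in $[-1,1]$ by
\[
u_\Omega=w(1+\rho),\qquad u_{\Omega-z_0}=w(1+\sigma),\qquad dS_\Omega=(1-E)\,dS^e .
\]
By (\ref{centered bounds}), $|\sigma|\le\frac n{n+2}$. Hence $\xi=\artanh\sigma$ satisfies
\begin{equation}\label{xi}
1\le\xi/\sigma\le k_n,
\end{equation}
where the quotient is read as $1$ when $\sigma=0$.

The hypothesis says that $(1+\rho)^{1/\alpha}(1-E)=(1-\rho)^{1/\alpha}(1+E)$ holds $m$-almost everywhere. Equivalently,
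\begin{equation}\label{rhoE}
\artanh\rho=\alpha\artanh E,
\end{equation}
with the values $\pm\infty$ allowed. In particular $E$ lies between $0$ and $\rho$.

It suffices to prove that $E=0$ almost everywhere. Indeed, $S_\Omega$ is then even, so $\Omega$ is symmetric about $z_0$ and $\sigma\equiv0$. By (\ref{rhoE}), $\langle z_0,\theta\rangle=w(\rho-\sigma)$ then vanishes $S_\Omega$-almost everywhere, which forces $z_0=0$.

We have two integral relations. The identity $\int\langle z_0,\theta\rangle\,dS_\Omega=0$ reads
\begin{equation}\label{rel1}
\int E(\rho-\sigma)\,dm=0 .
\end{equation}
Proposition \ref{refined}, applied to $\Omega-z_0$, gives $\int(1+\sigma)(1-E)\big(\xi+\frac{\gamma\sigma}{1-\sigma}\big)dm\le0$. Taking the even part of the integrand, we get
\begin{equation}\label{rel2}
\int\big(k\,\sigma(\sigma-E)+\gamma\sigma^2\big)\,dm\le0,\qquad
k=\frac\xi\sigma+\gamma\,\frac{1+\sigma^2}{1-\sigma^2}.
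\end{equation}

Case 1: $\Omega$ is centered. Then $\sigma=\rho$, so $\sigma(\sigma-E)\ge0$. With $\gamma>0$, (\ref{rel2}) gives $\rho=0$, and hence $E=0$, almost everywhere.

Case 2: $n\le4$. We may take $\gamma=\frac1{174}$. Since $|\sigma|\le\frac23$,
\[
1\le k\le\frac34\log5+\frac{13}{5\cdot174}<\frac54 .
\]
Add $\frac98$ times (\ref{rel1}) to (\ref{rel2}) and use $E\rho\ge E^2$. This gives
\[
\int\Big((k+\gamma)\sigma^2-\big(k+\tfrac98\big)\sigma E+\tfrac98E^2\Big)dm\le0 .
\]
The quadratic form in the integrand has discriminant
\[
\big(k-\tfrac98\big)^2-\tfrac92\gamma\le\tfrac1{64}-\tfrac3{116}<0 .
\]
It is therefore positive definite, and $E=0$ almost everywhere.

Case 3: $n\ge5$ and $\alpha\ge\alpha_n$. Put $\lambda=1/k_n$. Then $\alpha>1$ and $(1+\lambda)^2\le4\alpha\lambda$. By (\ref{rel1}), and (\ref{rel2}) with $\gamma=0$, the function
\[
J=\lambda\xi(\sigma-E)+E(\rho-\sigma)=(E-\sigma)(E-\lambda\xi)+E(\rho-E)
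\]
satisfies $\int J\,dm\le0$. Clearly $J\ge0$ where $E=0$. We claim that $J>0$ where $E\ne0$, which finishes the proof. As $J$ is even, we may assume $E>0$. Then $\rho>E$, unless $\rho=E=1$.

If $\sigma\le E$, then $\lambda\xi\le\max\{\sigma,0\}\le E$ by (\ref{xi}). Both terms in the second expression for $J$ are nonnegative. The last one is positive if $E<1$, and the first one is positive if $E=1$.

If $E<\sigma\le\rho$, the first expression shows that $J>0$.

If $\sigma>\rho$, let $e=\artanh E$, so that $0<E<e<\alpha e<\xi$. The concavity of $\tanh$ on $[0,\infty)$ gives $\frac{\sigma-\rho}{\xi-\alpha e}\le\frac{\sigma-E}{\xi-e}$. Hence
\[
J>\frac{\sigma-E}{\xi-e}\big(\lambda\xi^2-(1+\lambda)\xi e+\alpha e^2\big)\ge0 .\qedhere
\]
\end{proof}

\subsection{Uniqueness}
Let $\eta$ be a probability measure on $\Sn$ with smooth positive density, let $\alpha\ge1$, and put $p=1-\frac1\alpha\in[0,1)$. A convex body $\Omega$ of unit volume containing the origin is called a \emph{weak soliton} for $\eta$ if
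\begin{equation}\label{weak soliton}
u_\Omega^{1-p}\,dS_\Omega=c\,d\eta\qquad\text{for some }c>0 .
\end{equation}

\begin{proposition}\label{invariant unique}
Suppose that $\eta$ is invariant under a closed group $\Gamma\subset O(N)$ which fixes no nonzero vector. Then there is at most one $\Gamma$-invariant weak soliton for $\eta$, and it is smooth and strictly convex.
\end{proposition}

\begin{proof}
Every $\Gamma$-invariant convex body is centered, so its support function is positive. By (\ref{weak soliton}), the surface area measure of an invariant weak soliton has a positive Lipschitz density. The regularity statement follows from \cite{Caf} and Schauder theory.

Let $\Omega_0,\Omega_1$ be invariant weak solitons, with support functions $u_0,u_1$, and put $g=\log(u_1/u_0)$. The probability measure $d\omega=\frac1Nu_0\,dS_{\Omega_0}$ is proportional to $u_0^p\,d\eta$, and $\int g\,d\omega\ge0$ by Corollary \ref{logM}.

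Case 1: $p>0$. By Jensen's inequality,
\[
\frac{\int u_1^p\,d\eta}{\int u_0^p\,d\eta}=\int e^{pg}d\omega\ge\exp\Big(p\int g\,d\omega\Big)\ge1 .
\]
Exchanging the two bodies shows that equality holds. So $g$ is constant, and $g=0$ because the volumes agree.

Case 2: $p=0$. Now $\omega=\eta$, and exchanging the bodies gives $\int g\,d\eta=0$. For the invariant bodies $\Omega_s=[u_0e^{sg}]$, $0\le s\le1$, Corollary \ref{logM} and Theorem \ref{logBM} give
\[
0\ge\int\log\frac{u_{\Omega_s}}{u_0}\,d\eta\ge\frac1N\log|\Omega_s|\ge0 .
\]
Thus $|\Omega_s|=1$, and the support function of $\Omega_s$ is exactly $u_s=u_0e^{sg}$. Like $\Omega_0$, the body $\Omega_s$ minimizes $\int\log u_\Omega\,d\eta-\frac1N\log|\Omega|$ among invariant bodies. Using (\ref{Aleksandrov}) with invariant variations, we get $u_s\,dS_{\Omega_s}=N\,d\eta$.

Hence, at each $\theta\in\Sn$, the positive number $u_s\det(\nabla^2u_s+u_sI)$ does not depend on $s$. On the other hand, it is $e^{Nsg(\theta)}$ times a polynomial in $s$. This is possible only if $g(\theta)=0$.
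\end{proof}

Taking $\Gamma=\{\pm I\}$ and using Theorem \ref{symmetry}, we arrive at the classification we need.

\begin{corollary}\label{unique}
If $\eta$ is even and $\alpha\ge\alpha_n$, then there is at most one weak soliton for $\eta$. It is origin-symmetric, smooth and strictly convex.
\end{corollary}

\section{The rescaled flow}

In this section $\alpha\ge1$ is arbitrary. By Lemma \ref{point}, the solution of (\ref{main flow}) shrinks to a point $q_0$ as $\tau\to T^*$. For $\tau$ near $T^*$ we project onto the tangent space at $q_0$. This gives convex bodies $\tilde\Omega_\tau\subset\R^N$ which move by (\ref{projected}) and shrink to the origin. The speed is positive, so the origin is interior to each of them. Put
\[
t=-\frac1N\log|\tilde\Omega_\tau|,\qquad\hat\Omega_t=e^t\tilde\Omega_\tau,\qquad f_0=f(q_0,\cdot).
\]
Then $|\hat\Omega_t|=1$, and $t\to\infty$ as $\tau\to T^*$. Lemma \ref{point} gives $r_+^2\le Cr_-\le Ce^{-t}$ for $\tilde\Omega_\tau$. Therefore
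\begin{equation}\label{decay}
\Psi(X,\nu)=f_0(\nu)\big(1+O(e^{-t/2})\big)\qquad\text{on }\partial\tilde\Omega_\tau .
\end{equation}

\subsection{Entropy}
Let $\eta$ be the probability measure proportional to $f_0^{1/\alpha}d\theta$. For $z\in\Int\Omega$, write $u_z=u_{\Omega-z}$ and
\[
\cE(\Omega,z)=\frac1p\log\int u_z^p\,d\eta-\frac1N\log|\Omega|,\qquad
\cE(\Omega)=\sup_{z\in\Int\Omega}\cE(\Omega,z).
\]
When $p=0$, the first term is read as $\int\log u_z\,d\eta$. This is the scale invariant entropy of \cite{GN,AGN}, in the weighted form used in \cite{BG}.

Let $z$ be the centroid of $\Omega$, and let $e$ be the direction of a diameter. By (\ref{centered bounds}), $(N+1)u_z(\theta)\ge|\langle\theta,e\rangle|\diam\Omega$. Jensen's inequality then gives
\begin{equation}\label{entropy lower}
\cE(\Omega)\ge\log\frac{\diam\Omega}{|\Omega|^{1/N}}-C(n,\eta).
\end{equation}

\subsection{Monotonicity inequality}
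For $z\in\Int\tilde\Omega_\tau$ set
\[
\zeta=\frac{f_0K^\alpha}{u_z},\qquad d\omega=\frac{u_z\,dS_{\tilde\Omega_\tau}}{N|\tilde\Omega_\tau|},\qquad
\cR_z(t)=\frac{\int\zeta^{1+1/\alpha}d\omega}{\int\zeta^{1/\alpha}d\omega\int\zeta\,d\omega}.
\]
The measure $\omega$ has mass $1$, so $\cR_z\ge1$ by H\"older's inequality. Note that $\zeta^{1/\alpha}d\omega$ is proportional to $u_z^p\,d\eta$. As in \cite{CH}, the entropy becomes monotone once a decaying term is added.

\begin{lemma}\label{monotone}
There are constants $C_0$ and $t_0$ such that, for any fixed $z$ and all $t\ge t_0$ with $z\in\Int\tilde\Omega_\tau$,
\[
\frac d{dt}\Big(\cE(\tilde\Omega_\tau,z)+2C_0e^{-t/2}\Big)\le-\frac12\big(\cR_z(t)-1\big).
\]
\end{lemma}

\begin{proof}
We have $\partial_\tau\log u_z=-(\Psi/f_0)\zeta$ and $dt/d\tau=\int(\Psi/f_0)\zeta\,d\omega$. By (\ref{decay}),
\[
\frac d{dt}\cE(\tilde\Omega_\tau,z)
=1-\frac{\int(\Psi/f_0)\zeta^{1+1/\alpha}d\omega}{\int\zeta^{1/\alpha}d\omega\int(\Psi/f_0)\zeta\,d\omega}
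\le1-(1-C_0e^{-t/2})\cR_z(t).
\]
It remains to choose $t_0$ with $C_0e^{-t_0/2}\le\frac12$.
\end{proof}

\subsection{$C^0$ estimates}
\begin{corollary}\label{C0}
The diameter of $\hat\Omega_t$ is bounded. As $t\to\infty$, the entropies $\cE(\hat\Omega_t)$ and $\cE(\hat\Omega_t,0)$ have the same finite limit $\cE^\infty$. Moreover,
\begin{equation}\label{integrable}
\int_{t_0}^\infty\big(\cR_0(t)-1\big)\,dt<\infty .
\end{equation}
\end{corollary}

\begin{proof}
The bodies $\tilde\Omega_\tau$ are nested, so Lemma \ref{monotone} shows that $\cE(\hat\Omega_t)+2C_0e^{-t/2}$ is non-increasing. With (\ref{entropy lower}), this gives the diameter bound and the existence of $\cE^\infty$.

To control the entropy at the origin we argue as in \cite{GN}. Take $\tau_j\to T^*$ and $z_j\in\Int\tilde\Omega_{\tau_j}$ with $\cE(\tilde\Omega_{\tau_j},z_j)\to\cE^\infty$. Then $z_j\to0$, and for fixed $t\ge t_0$ Lemma \ref{monotone} gives
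\[
\cE(\hat\Omega_t,0)+2C_0e^{-t/2}=\lim_{j\to\infty}\cE(\tilde\Omega_\tau,z_j)+2C_0e^{-t/2}\ge\cE^\infty .
\]
Since $\cE(\hat\Omega_t,0)\le\cE(\hat\Omega_t)$, the two limits agree. Integrating Lemma \ref{monotone} with $z=0$ gives (\ref{integrable}).
\end{proof}

\section{Convergence to the Wulff shape}

At this stage the origin could still approach the boundary of $\hat\Omega_t$. For this reason we pass to weak solitons.

\begin{proposition}\label{limit}
Let $\alpha\ge1$. Every Hausdorff limit $\Omega$ of a sequence $\hat\Omega_{t_j}$ with $t_j\to\infty$ is a weak soliton for $\eta$.
\end{proposition}

\begin{proof}
By (\ref{integrable}), there are $t_j'\ge t_j$ with $t_j'-t_j\to0$ and $\cR_0(t_j')\to1$. We have $e^{t_j-t_j'}\hat\Omega_{t_j'}\subset\hat\Omega_{t_j}$, and all the $\hat\Omega_t$ have unit volume. So $\hat\Omega_{t_j'}\to\Omega$ as well, and we may assume that $\cR_0(t_j)\to1$.

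Take $z=0$ and put $b=1/\alpha\le1$. The function $\Lambda(y)=\log\int\zeta^yd\omega$ is convex with $\Lambda(0)=0$. Hence
\[
\log\cR_0=\int_0^1\!\!\int_0^b\Lambda''(y+y')\,dy\,dy'
\ge\int_0^{b/2}\!\!\int_0^{b/2}\Lambda''(y+y')\,dy\,dy'=\Lambda(b)-2\Lambda(b/2).
\]
Let $\omega'$ be the probability measure proportional to $\zeta^bd\omega$. The last inequality says that $\int\sqrt{d\omega'/d\omega}\,d\omega\ge\cR_0^{-1/2}$. So $\omega-\omega'\to0$ in total variation along $t_j$. Recall that $\omega'$ is proportional to $u_{\hat\Omega_t}^p\,d\eta$. Writing $u=u_\Omega\ge0$ and passing to the limit, we obtain
\[
u\,dS_\Omega=c\,u^p\,d\eta,\qquad c>0,
\]
where $u^p\equiv1$ if $p=0$. For $p=0$ this is (\ref{weak soliton}).

For $p>0$ we must also show that $\eta(\{u=0\})=0$. By Corollary \ref{C0}, $\int u_z^p\,d\eta\le\int u^p\,d\eta$ for all $z\in\Int\Omega$. Fix such a point $z$. For $0<\varepsilon<1$ we have $u_{\varepsilon z}=(1-\varepsilon)u+\varepsilon u_z$, so
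\[
\int u^p\,d\eta\ge(1-\varepsilon)^p\int u^p\,d\eta+\varepsilon^p\int_{\{u=0\}}u_z^p\,d\eta .
\]
Divide by $\varepsilon^p$ and let $\varepsilon\to0$. Since $p<1$ and $u_z>0$, we get $\eta(\{u=0\})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The measure $\eta$ is even and $\alpha\ge\alpha_n$. By Corollary \ref{C0}, Proposition \ref{limit} and Corollary \ref{unique}, there is exactly one weak soliton $W$. It is symmetric, smooth and strictly convex, and $\hat\Omega_t\to W$ in the Hausdorff distance.

To improve the convergence we use the small perturbation theorem of Y.~Wang \cite{Wang}. It concerns a degenerate parabolic equation which is smooth and uniformly parabolic near the jets of a given smooth solution. It states that any solution sufficiently close to the given one in $C^0$ satisfies an interior parabolic $C^{2,1/2}$ estimate. The constants depend only on the bounds for the given solution and for the equation near its jets.

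Let $t_j\to\infty$ be arbitrary, with corresponding times $\tau_j$, and set
\[
\Omega^j_s=e^{t_j}\tilde\Omega_{\tau_j+s\exp(-(1+n\alpha)t_j)} .
\]
These bodies move with speed $\Psi(e^{-t_j}X,\nu)K^\alpha$, and the coefficient tends smoothly to $f_0(\nu)$. Let $W^j_s$ solve the same equation with initial value $W$. On a fixed interval $[0,s_0]$, $W^j_s$ converges smoothly to the homothetic solution $W_s$ with speed $f_0K^\alpha$. We have $\Omega_0^j\to W$. Comparison with dilates of $W$ moving with speeds $(1\pm\varepsilon)f_0K^\alpha$ then shows that $\Omega^j_s$ exists on $[0,s_0]$ for large $j$, and converges uniformly to $W_s$.

Locally, $\partial\Omega^j_s$ and $\partial W^j_s$ are graphs of convex solutions of
\[
v_s=\Psi(e^{-t_j}X,\nu)\,(1+|Dv|^2)^{\frac{1-(n+2)\alpha}2}(\det D^2v)^\alpha .
\]
With the determinant extended by zero outside the cone of nonnegative matrices, Wang's theorem applies uniformly in $j$. By interpolation, $\partial\Omega^j_s\to\partial W_s$ in $C^2$ for $s\in[s_0/2,s_0]$. The equation is then uniformly parabolic along these solutions, and Schauder estimates give $\partial\Omega^j_{s_0}\to\partial W_{s_0}$ in $C^\infty$.

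The normalized time corresponding to $s=s_0$ depends continuously on $t_j$ and tends to infinity with it, so it takes every large value. Thus $\partial\hat\Omega_t\to\partial W$ in $C^\infty$ as $t\to\infty$.
\end{proof}

\begin{remark}
Suppose that $f$ and the initial hypersurface are invariant under a group of isometries which fixes $q_0$ but no nonzero tangent vector at $q_0$. Then Proposition \ref{invariant unique} can replace Corollary \ref{unique} in the proof above. The rescaled flow converges smoothly to the unique invariant soliton, for every $n$ and every $\alpha\ge1$, whether or not $f$ is even.
\end{remark}

\begin{thebibliography}{99}
\bibitem{A98} B. Andrews, {\em Evolving convex curves},/Calc. Var. Partial Differential Equations {\bf 7} (1998), 315--371.
\bibitem{A99} B. Andrews, {\em Gauss curvature flow: the fate of the rolling stones}, Invent. Math. {\bf 138} (1999), 151--161.
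\bibitem{A00} B. Andrews, {\em Motion of hypersurfaces by Gauss curvature}, Pacific J. Math. {\bf 195} (2000), 1--34.
\bibitem{AGN} B. Andrews, P. Guan, L. Ni, {\em Flow by powers of the Gauss curvature}, Adv. Math. {\bf 299} (2016), 174--201.
\bibitem{Bor} K. J. B\"or\"oczky, {\em The logarithmic Minkowski conjecture and the $L_p$-Minkowski problem}, arXiv:2210.00194.
\bibitem{BG} K. J. B\"or\"oczky, P. Guan, {\em Anisotropic flow, entropy, and $L^p$-Minkowski problem}, Canad. J. Math. {\bf 77} (2025), 1--20.
\bibitem{BK} K. J. B\"or\"oczky, P. Kalantzopoulos, {\em Log-Brunn--Minkowski inequality under symmetry}, Trans. Amer. Math. Soc. {\bf 375} (2022), 5987--6013.
\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang, {\em The log-Brunn--Minkowski inequality}, Adv. Math. {\bf 231} (2012), 1974--1997.
\bibitem{BS} K. J. B\"or\"oczky, C. Saroglou, {\em Uniqueness when the $L_p$ curvature is close to be a constant for $p\in[0,1)$}, Calc. Var. Partial Differential Equations {\bf 63} (2024).
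\bibitem{BCD} S. Brendle, K. Choi, P. Daskalopoulos, {\em Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. {\bf 219} (2017), 1--16.
\bibitem{Caf} L. A. Caffarelli, {\em A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, and {\em Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. {\bf 131} (1990), 129--134 and 135--150.
\bibitem{CH} M. Chen, J. Huang, {\em Flow by powers of the Gauss curvature in space forms}, arXiv:2111.01951.
\bibitem{CFL} S. Chen, Y. Feng, W. Liu, {\em Uniqueness of solutions to the logarithmic Minkowski problem in $\R^3$}, Adv. Math. {\bf 411} (2022).
\bibitem{CHLL} S. Chen, Y. Huang, Q.-R. Li, J. Liu, {\em The $L_p$-Brunn--Minkowski inequality for $p<1$}, Adv. Math. {\bf 368} (2020).
\bibitem{CLZ} S. Chen, Q.-R. Li, G. Zhu, {\em On the $L_p$ Monge--Amp\`ere equation}, J. Differential Equations {\bf 263} (2017), 4997--5011.
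\bibitem{Chow} B. Chow, {\em Deforming convex hypersurfaces by the $n$th root of the Gaussian curvature}, J. Differential Geom. {\bf 22} (1985), 117--138.
\bibitem{CF} D. Cordero-Erausquin, A. Figalli, {\em Regularity of monotone transport maps between unbounded domains}, Discrete Contin. Dyn. Syst. {\bf 39} (2019), 7101--7112.
\bibitem{CK} D. Cordero-Erausquin, B. Klartag, {\em Moment measures}, J. Funct. Anal. {\bf 268} (2015), 3834--3866.
\bibitem{Fa} M. Fathi, {\em Stein kernels and moment maps}, Ann. Probab. {\bf 47} (2019), 2172--2185.
\bibitem{F} W. J. Firey, {\em Shapes of worn stones}, Mathematika {\bf 21} (1974), 1--11.
\bibitem{Gage} M. Gage, {\em Evolving plane curves by curvature in relative geometries}, Duke Math. J. {\bf 72} (1993), 441--466.
\bibitem{GL} M. Gage, Y. Li, {\em Evolving plane curves by curvature in relative geometries II}, Duke Math. J. {\bf 75} (1994), 79--98.
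\bibitem{GN} P. Guan, L. Ni, {\em Entropy and a convergence theorem for Gauss curvature flow in high dimension}, J. Eur. Math. Soc. {\bf 19} (2017), 3735--3761.
\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits, {\em Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. {\bf 13} (1995), 541--559.
\bibitem{Kl} B. Klartag, {\em Logarithmically-concave moment measures I}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014, 231--260.
\bibitem{KM} A. V. Kolesnikov, E. Milman, {\em Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. {\bf 277} (2022).
\bibitem{Mil} E. Milman, {\em A sharp centro-affine isospectral inequality of Szeg\"o--Weinberger type and the $L^p$-Minkowski problem}, arXiv:2103.02994.
\bibitem{OAI} OpenAI, {\em The logarithmic Brunn--Minkowski conjecture}, preprint, September 2026.
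\bibitem{Sch} R. Schneider, {\em Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{Tso} K. Tso, {\em Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. {\bf 38} (1985), 867--882.
\bibitem{WZ} X.-J. Wang, X. Zhu, {\em K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. {\bf 188} (2004), 87--103.
\bibitem{Wang} Y. Wang, {\em Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. {\bf 62} (2013), 671--697.
\bibitem{XL} D. Xi, G. Leng, {\em Dar's conjecture and the log-Brunn--Minkowski inequality}, J. Differential Geom. {\bf 103} (2016), 145--189.
\bibitem{Yag} H. Yagisita, {\em Non-uniqueness of self-similar shrinking curves for an anisotropic curvature flow}, Calc. Var. Partial Differential Equations {\bf 26} (2006), 49--55.
\end{thebibliography}
\end{document}
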